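\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[2]{\underline{\textsc{Step #1}}: \textsc{#2}.}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title{Homogeneous Navier--Stokes flows that do not decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free decay of spatially homogeneous random solutions of the Navier--Stokes equations at fixed viscosity. In every dimension $d\ge4$ we construct a smooth, ergodic solution with zero mean that keeps all but an arbitrarily small fraction of its energy forever. In dimension three we prove the same for the variance of a diffusing scalar carried by an unforced flow. This flow can be taken to decay uniformly like $t^{-\gamma}$ for any $\gamma<\frac12$, and no $\gamma>\frac12$ is possible. The proof builds an infinite inverse cascade with summable losses. The problem for the velocity itself in dimensions two and three remains open.
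\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the unforced Navier--Stokes system
\begin{equation}\label{NS}\tag{NS}
\partial_tu+\dv(u\otimes u)+\nabla p=\Delta u,\qquad \dv u=0
\end{equation}
on $\R^d\times[0,\infty)$, and scalars of diffusivity $\kappa>0$ carried by it,
\begin{equation}\label{AD}\tag{AD}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta .
\end{equation}
All solutions are bounded and mild, hence determined by their initial data.

A \emph{homogeneous solution} is a probability measure on continuous functions of $(x,t)$ that is invariant under space translations and is carried by a uniformly bounded family of solutions. It is \emph{ergodic} if every translation invariant event has probability $0$ or $1$. Its mean $\E u$ is conserved, and its mean energy
\[
E(t):=\tfrac12\,\E|u(x,t)|^2
\]
does not depend on $x$. This is the standard model of freely decaying homogeneous turbulence. Random constants are homogeneous solutions, and they are excluded by requiring ergodicity and zero mean. Before any decay law can be discussed, there is a qualitative question.
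\begin{center}
\emph{Does $E(t)$ tend to zero for every ergodic homogeneous solution with zero mean?}
\end{center}
The same can be asked of the variance $\E\theta^2$. For the heat equation the answer is yes, by the spectral theorem. For periodic solutions it is yes by the Poincar\'e inequality. A counterexample must move its energy to infinitely large scales, staying ahead of the diffusive length $\sqrt t$ and using no forcing.

\subsection{Persistence of the mean energy (Section~\ref{S:hom})}
From dimension four on, the answer is no.

\begin{theorem}\label{T:energy}
Let $d\ge4$ and $\eps\in(0,1)$. There is an ergodic homogeneous solution of \eqref{NS} with smooth samples such that $\E u=0$, $|u(\cdot,0)|\le\eps$ and
\[
E(t)\ge(1-\eps)E(0)>0\qquad\forall t\ge0 .
\]
\end{theorem}

\begin{remark}
We do not settle the question for the velocity when $d=2$ or $d=3$. The solution has the form $u=(v,\frac\eps2\theta,0,\dots,0)$ with $(v,\theta)$ as in the next theorem, and $v$ needs three space variables. Theorem~\ref{T:energy} does show that a proof of decay for $d=3$ would have to use the dimension.
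\end{remark}

\subsection{Passive scalars in three dimensions (Sections~\ref{S:unmix} and~\ref{S:hom})}
For scalars the answer is no in the physical dimension, even in a flow that comes to rest uniformly.

\begin{theorem}\label{T:scalar}
Let $\kappa>0$, $\eps\in(0,1)$ and $\gamma\in(0,\frac12)$. There is an ergodic homogeneous solution $(v,\theta)$ of \eqref{NS}--\eqref{AD} on $\R^3$, with smooth samples and $\E v=0$, $\E\theta=0$, such that
\begin{itemize}
\item[(i)] $|v(\cdot,0)|\le\eps$, and $|v(\cdot,t)|\le3(1+t)^{-\gamma}$ for all $t\ge0$;
\item[(ii)] $\theta(\cdot,0)$ is a random translate of $\cos(\xi\cdot x)$ for a fixed $\xi\ne0$;
\item[(iii)] $\E\,\theta(x,t)^2\ge(1-\eps)\,\E\,\theta(x,0)^2$ for all $t\ge0$.
\end{itemize}
\end{theorem}

The range of $\gamma$ is optimal up to the endpoint.

\begin{proposition}\label{P:sharp}
Let $(v,\theta)$ be an ergodic homogeneous solution with $\E\theta=0$. If $|v(\cdot,t)|\le C(1+t)^{-\gamma}$ for some $\gamma>\frac12$, then $\E\,\theta(x,t)^2\to0$ as $t\to\infty$.
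\end{proposition}

\subsection{The mechanism (Sections~\ref{S:block} and~\ref{S:glue})}
A shear with a sawtooth profile can turn a plane wave of length $\ell_n$ into one of length $\ell_{n+1}\gg\ell_n$. For the loss to be small this must take a time much shorter than $\ell_n^2$, and then the shear must stop. Viscosity alone stops it only at time $\ell_n^2$, which is too late.

We stop it with a second, transverse shear that depends only on the height $z$. This one starts in thin layers and has a very large amplitude, so its Gaussian tail advances as a sharp front. Ahead of the front the first shear is undisturbed. Behind it the first shear is destroyed by enhanced dissipation.

Each such pair of shears solves \eqref{NS} exactly, but it is strongly unstable, and we need infinitely many pairs. We store the initial shears of different scales in disjoint horizontal slabs, which makes their interactions exponentially small. The usual Gr\"onwall bound for the instability is slightly too large to be beaten by this smallness. An anisotropic energy with an analytic weight closes the gap.

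\subsection{Related literature}
Finite energy solutions on $\R^d$ lose all their energy, see Masuda \cite{Ma} and Wiegner \cite{Wi}. For homogeneous turbulence, algebraic decay laws were proposed by Kolmogorov \cite{Ko} and Saffman \cite{Sa}, and by Corrsin \cite{Co} for scalars. Batchelor \cite{Ba} argued instead that in two dimensions the energy is essentially conserved while its scale grows. Homogeneous statistical solutions were constructed by Vishik and Fursikov \cite{VF}, see also \cite{FT,DFK}.

For bounded planar flows that are periodic in one direction, the long time behavior was determined by Gallay and Slijep\v cevi\'c \cite{GS}. In the whole plane there are averaged bounds for the vorticity \cite{Ga}, which do not give decay of the energy. For scalar conservation laws with almost periodic data, Panov \cite{Pa} characterized the convergence to the mean. We know of no earlier ergodic solution of \eqref{NS} with zero mean, in any dimension, whose energy or scalar variance is proved not to vanish in the limit.

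Several ingredients below are borrowed. Unmixing through infinitely many scales appears in Depauw's example \cite{De}, and cascades of alternating shears in \cite{DEIJ,CCS}, all with prescribed velocity. A passive scalar serves as an extra velocity component in \cite{JY,BDL}, and in \cite{JS} for the forced equations in dimension four. For enhanced dissipation by shears see \cite{BCZ}. Lacunary hierarchies of viscously decaying flows were used for the unforced equations by Coiculescu and Palasek \cite{CP}. A shrinking analytic weight in a slow direction is used by Chemin, Gallagher and Paicu \cite{CGP}, and spatially weighted energies by Zelik \cite{Ze}. The combination of compactness and the strong maximum principle in Lemma~\ref{L:kill} follows \cite[Lemma 2.1]{KNSS}.

\section{Tools}

Points of $\R^3$ are written $x=(x_1,x_2,z)$, and the first two variables are called horizontal.

\subsection{Bounded mild solutions}\label{S:mild}
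We use the following standard facts, see \cite[Sections 3 and 4]{KNSS}. Let $\PP$ be the Leray projector. The operator $e^{t\Delta}\PP\dv$ is a convolution whose kernel has $L^1$ norm at most $Ct^{-1/2}$. A bounded divergence-free datum generates a unique mild solution, which exists as long as it stays bounded. If $|u|\le1$ on $[0,T)$ and $\|u(0)\|_{C^k}\le L$, then $\|u(t)\|_{C^k}\le C(k,L)$ on $[0,T)$.

We also use the Gaussian tail bound
\begin{equation}\label{tail}
e^{t\partial_z^2}\mathbf 1_Z(z)\le2\exp\big(\alpha^2t-\alpha\dist(z,Z)\big)\qquad\forall\alpha\ge0,\quad Z\subset\R\text{ closed}.
\end{equation}

\subsection{Weighted norms}\label{S:weights}
Consider functions that are periodic in $x_1$ and $x_2$, with periods in $[2\pi,2\pi\ell]$. Write $\langle g\rangle(z)$ for the horizontal average. With $\mu:=1/(10\ell)$ and $z_0\in\R$, set
\[
\|g\|_{z_0}^2:=\int_\R\langle|g|^2\rangle(z)\,e^{-2\mu|z-z_0|}\,dz ,
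\]
and let $(\cdot,\cdot)_{z_0}$ be the scalar product.

\begin{lemma}\label{L:weights}
The following hold with constants independent of $\ell$ and $z_0$.
\begin{itemize}
\item[(a)] $\PP$ and $\QQ:=\mathrm{Id}-\PP$ are bounded for $\|\cdot\|_{z_0}$.
\item[(b)] $(\Delta g,g)_{z_0}\le-\frac12\|\nabla g\|_{z_0}^2+2\mu^2\|g\|_{z_0}^2$ and $|(\PP\dv G,g)_{z_0}|\le C\|G\|_{z_0}(\|\nabla g\|_{z_0}+\mu\|g\|_{z_0})$.
\item[(c)] If $|g|\le e^{-\mu\dist(z,Z)}$, then $\|g\|_{z_0}\le C\ell^{1/2}e^{-\frac\mu2\dist(z_0,Z)}$.
\item[(d)] If $\|g\|_{C^1}\le L$, then $|g(x_1,x_2,z_0)|^5\le C(L)\,\ell^2\|g\|_{z_0}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
On the horizontal Fourier mode $k=0$, the operator $\QQ$ is the projection on the vertical component. On a mode $k\ne0$ it is this projection plus a convolution in $z$ with a kernel bounded by $C|k|e^{-|k||z|}$. Since $|k|\ge10\mu$, Young's inequality gives (a). Then (b) follows by integrating by parts, and (c) by the triangle inequality. For (d), integrate $|g|^2$ over the ball of radius $|g(x)|/(2L)$ centered at $x=(x_1,x_2,z_0)$.
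\end{proof}

\subsection{Comparison with a phase}
Let $Q_R:=[-R,R]^3$ and $\|g\|_B^2:=\limsup_{R\to\infty}\fint_{Q_R}|g|^2$. This defines a seminorm.

\begin{lemma}\label{L:phase}
Let $v$ be bounded and divergence-free. Let $\Theta$ be a complex solution of \eqref{AD} with drift $v$, with $|\Theta|\le1$ and $\nabla\Theta$ bounded. If $\Phi$ is real and Lipschitz on $\R^3\times[T,T']$, then
\[
\|\Theta-e^{i\Phi}\|_B^2(T')\le\|\Theta-e^{i\Phi}\|_B^2(T)+4\sup_x\int_T^{T'}|\partial_t\Phi+v\cdot\nabla\Phi|\,dt+\kappa\int_T^{T'}\|\nabla\Phi\|_\infty^2\,dt .
\]
\end{lemma}

\begin{proof}
The difference $\eta=\Theta-e^{i\Phi}$ satisfies $|\eta|\le2$ and
\[
\partial_t\eta+v\cdot\nabla\eta-\kappa\Delta\Theta=-ie^{i\Phi}(\partial_t\Phi+v\cdot\nabla\Phi).
\]
Multiply by $2\bar\eta$, take real parts and average over $Q_R$. The boundary terms are $O(1/R)$, and $2\operatorname{Re}\nabla\Theta\cdot\nabla\bar\eta\ge-|\nabla\Phi|^2$.
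\end{proof}

\section{A shear that is switched off by a front}\label{S:block}

\subsection{Parameters and cut-offs}
Fix $b\in(1,\frac98]$ such that
\begin{equation}\label{b}
\gamma\Big(2+\frac{b-1}4\Big)<2-b ,
\end{equation}
and define
\[
\ell_n:=2^{\lfloor b^n\rfloor},\quad K_n:=\frac{\ell_{n+1}}{\ell_n},\quad t_n:=K_n^{1/4}\ell_n^2,\quad q_n:=n^4,\quad A_n:=q_n^{12},\quad d_n:=\frac{\ell_n}{q_nA_n}.
\]
The construction starts at a large index $n_0$, and all statements are meant for $n_0$ large enough. Constants $C$ do not depend on $n$ or $n_0$. The symbol $o(1)$ denotes a quantity that vanishes as the index tends to infinity, uniformly in $n_0$. We will constantly use
\[
K_n=\ell_n^{\,b-1+o(1)},\qquad K_{n+1}=K_n^{\,b+o(1)},\qquad\exp(n^C)=K_n^{o(1)} .
\]

Let $\zeta(z):=\dist(z,\Z)$. Choose smooth $1$-periodic functions $c_n$ and $\chi_n$ such that
\begin{itemize}
\item $c_n\ge0$ has average $1$, is supported in $\{\zeta\ge\frac12-\frac1{q_n}\}$, and $|c_n^{(k)}|\le C_kq_n^{k+1}$;
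\item $0\le\chi_n\le1$ vanishes on $\{\zeta\ge\frac12-\frac2{q_n}\}$, equals $1$ on $\{\zeta\le\frac12-\frac3{q_n}\}$, and $|\chi_n^{(k)}|\le C_kq_n^k$.
\end{itemize}
Set
\[
a_n(z):=\chi_n(z)\,\chi_n\big(z+\tfrac12\big)\prod_{j>n}\chi_j\Big(\frac{A_j\ell_n}{\ell_j}z\Big),\qquad Z_n:=\spt\Big[a_n\Big(\frac{\cdot}{\ell_n}\Big)c_n\Big(\frac{A_n\,\cdot}{\ell_n}\Big)\Big].
\]
The product is locally finite and $|a_n^{(k)}|\le C_kq_n^k$. Comparing the supports of $c_n$ and $\chi_n$ gives
\begin{equation}\label{sep}
\dist\big(\spt a_j(\cdot/\ell_j),Z_n\big)\ge d_n\qquad\forall j<n .
\end{equation}
The $j$-th factor of the product differs from $1$ on at most a fraction $C/q_j$ of any interval $[-R,R]$. Therefore
\begin{equation}\label{density}
\|\mathbf 1_{\{a_n\ne1\}}\|_B^2\le Cn^{-3}.
\end{equation}
Finally, let $\sigma_n(y)=\sum_{1\le|k|\le q_n}\hat\sigma_ke^{iky}$ be the Fej\'er mean of order $q_n$ of the $2\pi$-periodic function equal to $y$ on $(-\pi,\pi)$. Then $|\sigma_n|\le\pi$ and $|\hat\sigma_k|\le1/|k|$. By Parseval's identity,
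\begin{equation}\label{saw}
\fint_0^{2\pi}|e^{i\sigma_n(y)}-e^{iy}|^2\,dy\le\frac C{q_n}.
\end{equation}

\subsection{The front}
In the rest of this section we drop the index $n$ and work in units in which $\ell_n=1$. Let $G$ be the heat kernel on $\R$ and set
\[
\Sigma(z,t):=e^A\sum_{k\in\Z}G(z-k,t+A^{-2}),\qquad\tau(z):=\frac{\zeta(z)^2}{4A},\qquad\tau^\pm:=\tau\pm A^{-3/2}.
\]
The function $\Sigma$ is positive and solves the heat equation. Its Fourier series gives
\begin{equation}\label{Sigma decay}
|\Sigma-e^A|\le CAe^Ae^{-t}\qquad\forall t\ge0 .
\end{equation}
The next lemma says that a front reaches the height $z$ at time $\tau(z)$.

\begin{lemma}\label{L:front}
For $-\frac12A^{-2}\le t\le A^{-1}$ we have
\begin{equation}\label{Sigma der}
|\partial_z^i\Sigma|\le CA^{2i}\Sigma\quad(i\le3),\qquad|\partial_z\Sigma|+|\partial_z^2\Sigma|\ge\Sigma .
\end{equation}
For $0\le t\le A^{-1}$ we have
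\begin{equation}\label{Sigma size}
\Sigma\le e^{-\sqrt A/4}\ \text{ if }t\le\tau^-,\qquad\Sigma\ge e^{\sqrt A/4}\ \text{ if }t\ge\tau^+,\qquad\Sigma\ge e^{A/2}\ \text{ if }t\ge\tfrac1{2A}.
\end{equation}
\end{lemma}

\begin{proof}
Put $s=t+A^{-2}\in[\frac12A^{-2},2A^{-1}]$. We have $\sum_k(1+|z-k|)^3G(z-k,s)\le CG(\zeta,s)$. This gives the upper bounds in \eqref{Sigma der}. It also gives
\[
\log\Sigma=A\,\frac{s-\tau}s+O(\log A),
\]
which implies \eqref{Sigma size} because $\tau\le1/(16A)$.

For the lower bound in \eqref{Sigma der}, suppose first that $\zeta\ge2\sqrt s$. Then every term of the sum satisfies $\partial_z^2G\ge G/(2s)$. If $\zeta<2\sqrt s$, the nearest term satisfies $|\partial_zG|+|\partial_z^2G|\ge cs^{-1/2}G$, while the other terms and their derivatives add up to $O(e^{-1/(20s)})$.
\end{proof}

By \eqref{Sigma der} and the heat equation, $\Sigma$ varies by a factor $1+O(1/A)$ on every cylinder
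\begin{equation}\label{cyl}
[z_0-\delta,z_0+\delta]\times[t_0-\delta^2,t_0]\qquad\text{with }\delta\le A^{-3},\quad0\le t_0\le A^{-1}.
\end{equation}

The other scales will produce a small extra drift. Let $s_n:=t_{n-1}/\ell_n^2=K_{n-1}^{-7/4}$. We call a bounded smooth real function $\omega(z,t)$ \emph{admissible} if
\[
\int_0^{1/A}\|\omega(t)\|_\infty\,dt\le5A^{-1/2}\qquad\text{and}\qquad\|\omega(t)\|_\infty\le1+t^{-1/2}\quad\forall t\ge s_n/2 .
\]
Set
\[
g:=\frac a\tau,\qquad f^0(z):=g(z)\,c(Az).
\]
On $\spt a$ the function $\tau$ is smooth and $\tau\ge1/(q^2A)>A^{-3/2}$. Hence $|g|$, $|g'|$ and $f^0$ are bounded by $H:=Cq^3A$, and $\Sigma(\cdot,0)\le1$ on $\spt f^0$. For $1\le|k|\le q$, let $f_k$ be the bounded solution of
\begin{equation}\label{fk}
\partial_tf_k+ik(\Sigma+\omega)f_k=\partial_z^2f_k,\qquad f_k(\cdot,0)=f^0 .
\end{equation}
The modulus $|f_k|$ is a subsolution of the heat equation. Thus $\|f_k(t)\|_\infty$ is non-increasing and $|f_k|\le e^{t\partial_z^2}f^0\le H$.

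\begin{lemma}\label{L:kill}
If $\omega$ is admissible, then $\Sigma|f_k|\le A^{30}$ on $\R\times[0,A^{-1}]$.
\end{lemma}

\begin{proof}
Suppose that for infinitely many $n$ there are $\omega$ and $k$ for which the supremum $m$ of $\Sigma|f_k|$ on this strip exceeds $A^{30}$. Pick $(z_0,t_0)$ at which $\Sigma|f_k|\ge(1-1/A)m$. Since $|f_k|\le H$, we have $\Sigma(z_0,t_0)\ge A^{28}$. Define $\delta>0$ by
\[
|\alpha_1|+|\alpha_2|=1,\qquad\alpha_1:=k\delta^3\partial_z\Sigma(z_0,t_0),\quad\alpha_2:=k\delta^4\partial_z^2\Sigma(z_0,t_0).
\]
By \eqref{Sigma der} we have $\delta<1$ and $|k|\delta^4\Sigma(z_0,t_0)\le1$. In particular $\delta\le A^{-7}$. If the cylinder \eqref{cyl} meets $\{t=0\}$, then $f^0$ vanishes on the intersection, because $\Sigma>1$ there. In this case we extend $f_k$ and $\omega$ by zero to negative times, and \eqref{fk} holds in the whole cylinder.

For $|\eta|\le1$ and $-1\le s\le0$, define
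\[
w(\eta,s):=\frac{f_k(z_0+\delta\eta,t_0+\delta^2s)}{f_k(z_0,t_0)}\exp\Big(ik\int_{t_0}^{t_0+\delta^2s}\Sigma(z_0,t)\,dt\Big).
\]
Then $w(0,0)=1$, and $|w|\le1+O(1/A)$ by the choice of $(z_0,t_0)$. Taylor's formula and $\partial_t\partial_z\Sigma=\partial_z^3\Sigma$ give
\[
\partial_sw+i\big(\alpha_1\eta+\tfrac12\alpha_2\eta^2+\mathcal E\big)w=\partial_\eta^2w,\qquad\|\mathcal E\|_{L^1_sL^\infty_\eta}\le C|k|\delta^5A^6\Sigma(z_0,t_0)+5qA^{-1/2}.
\]
The last bound is at most $C\delta A^6+5q^{-5}$, which tends to zero.

Thus $w$ is the sum of a bounded caloric function, the heat potential of a bounded source, and a term that tends to zero uniformly. Along a subsequence, $w$ converges locally uniformly on $(-1,1)\times(-1,0]$. The limit solves the same equation with $\mathcal E=0$ and $|\alpha_1|+|\alpha_2|=1$, and it satisfies $|w|\le1=w(0,0)$. Since $(\partial_s-\partial_\eta^2)|w|^2=-2|\partial_\eta w|^2$, the strong maximum principle gives $|w|\equiv1$ and $\partial_\eta w\equiv0$. The equation then forces $\alpha_1\eta+\frac12\alpha_2\eta^2$ to be independent of $\eta$, a contradiction.
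\end{proof}

\subsection{The building block}
The phase that the shear will remove from the scalar is
\[
\phi(y,z,t):=\sigma(y+e^At)\,g(z)\,\big(\tau^-(z)-t\big)_+ .
\]
We have $|\sigma'|\le2q$, and $|\tau'|\le q\tau$ on $\spt a$. Also $e^As_n\le K_{n-1}^{-1}$. It follows that
\begin{equation}\label{phi}
|\nabla\phi|\le Cq,\qquad\phi=0\ \text{ for }t\ge A^{-1},\qquad|\phi(y,z,s_n)-a(z)\sigma(y)|\le\frac Cq .
\end{equation}

\begin{proposition}\label{P:block}
Let $\omega$ be admissible and let $h$ be the bounded solution of
\[
\partial_th+(\Sigma-e^A+\omega)\partial_yh=\Delta h,\qquad h(y,z,0)=\sigma(y)f^0(z).
\]
Then $h=\sum_{1\le|k|\le q}h_k(z,t)e^{iky}$, and
\begin{align}
\sum_k|h_k|&\le A^2e^{-t}\,e^{t\partial_z^2}\mathbf 1_{\spt f^0},\label{h size}\\
\|\nabla h(t)\|_\infty&\le A^{34}(1+t^{-1/2})e^{-t}\qquad\forall t\ge s_n,\label{h grad}\\
\int_0^\infty\big|\partial_t\phi+(\Sigma-e^A)\partial_y\phi+h\big|\,dt&\le\frac Cq\qquad\forall(y,z).\label{h phase}
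\end{align}
\end{proposition}

\begin{proof}
We have $h_k=\hat\sigma_k\exp(ike^At-k^2t)f_k$, which gives \eqref{h size}. Lemma~\ref{L:kill} and \eqref{Sigma size} also give
\begin{equation}\label{dead}
\|f_k(t)\|_\infty\le A^{30}e^{-A/2}\qquad\forall t\ge\tfrac1{2A}.
\end{equation}

\underline{\textsc{Proof of \eqref{h grad}}}. Suppose that $|k(\Sigma+\omega)|\le\delta^{-2}$ on the backward parabolic cylinder of radius $\delta$ at $(z,t)$. The interior estimate for the heat equation then gives $|\partial_zf_k(z,t)|\le C\delta^{-1}\sup|f_k|$, the supremum being taken on the cylinder.

For $s_n\le t\le A^{-1}$ take $\delta^{-2}=C(A^6+q\Sigma(z,t)+1/t)$. By Lemma~\ref{L:kill}, $\sup|f_k|\le CA^{30}/(1+\Sigma(z,t))$. For $t\ge A^{-1}$ take $\delta^{-2}=CA^2e^A$ and use \eqref{Sigma decay} and \eqref{dead}. In both cases $|\partial_zf_k|\le CA^{33}(1+t^{-1/2})$. Summing over $k$ proves \eqref{h grad}.

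\underline{\textsc{Proof of \eqref{h phase}}}. The expression to be estimated equals
\[
h-\sigma(y+e^At)\,g(z)\,\mathbf 1_{\{t<\tau^-\}}+\Sigma\,\partial_y\phi .
\]
The last term contributes at most $Cqe^{-\sqrt A/4}$. The times $t\ge\tau^+$ contribute at most $qA^{30}e^{-\sqrt A/4}$, by Lemma~\ref{L:kill}, \eqref{Sigma size} and \eqref{dead}. The times $\tau^-\le t\le\tau^+$ contribute at most $2qHA^{-3/2}$.

Now let $t<\tau^-(z)$. Since $\Sigma$ is caloric, Duhamel's formula gives
\[
|f_k-e^{t\partial_z^2}f^0|(z,t)\le qH\big(t\Sigma(z,t)+5A^{-1/2}\big)\le CqHA^{-1/2}.
\]
Write $c-1=\Gamma'$ with $|\Gamma|\le1$. Then $f^0-g=A^{-1}\partial_z\big(g\,\Gamma(A\cdot)\big)-A^{-1}g'\,\Gamma(A\cdot)$, so that
\[
|e^{t\partial_z^2}f^0-g|\le CH\big(t^{1/2}+A^{-1}t^{-1/2}\big).
\]
Moreover $1-e^{-k^2t}\le q^2/A$. We integrate these bounds over $t\le A^{-1}$ and use $\sum_k|\hat\sigma_k|\le q$. The total is at most $Cq^2HA^{-3/2}=Cq^5A^{-1/2}=C/q$.
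\end{proof}

\section{Gluing the scales}\label{S:glue}

For odd $n$ put $e_n:=(1,0,0)$ and $y_n:=x_1$. For even $n$ put $e_n:=(0,1,0)$ and $y_n:=x_2$. Write $\partial_n:=e_n\cdot\nabla$. All the fronts are present from the start:
\[
S_n(z,t):=\frac1{\ell_n}\Big(\Sigma_n\Big(\frac z{\ell_n},\frac t{\ell_n^2}\Big)-e^{A_n}\Big),\qquad\mathcal S:=\sum_{n\ge n_0}S_ne_n .
\]
The field $\mathcal S$ solves \eqref{NS}, and \eqref{Sigma decay} gives
\begin{equation}\label{S}
\|S_n(t)\|_\infty\le K_n^{o(1)}\ell_n^{-1}e^{-t/\ell_n^2}.
\end{equation}

The other shears are added one at a time, starting from $V_{n_0-1}:=\mathcal S$. We split each $V_n$ into $M_n:=\langle V_n\rangle$, which is horizontal, and $N_n:=V_n-M_n$. Given $V_{n-1}$, let $U_n(y_n,z,t)$ solve
\begin{equation}\label{U eq}
\partial_tU_n+(M_{n-1}\cdot e_n)\,\partial_nU_n=\Delta U_n,\qquad U_n(\cdot,0)=\frac{K_n}{\ell_n}\,\sigma_n\Big(\frac{y_n}{\ell_n}\Big)f_n^0\Big(\frac z{\ell_n}\Big).
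\end{equation}
Let $V_n$ be the mild solution of \eqref{NS} with datum $V_{n-1}(0)+U_n(0)e_{n+1}$, and write
\[
\overline V_n:=V_{n-1}+U_ne_{n+1},\qquad r_n:=V_n-\overline V_n,\qquad D_n(z):=\dist\Big(z,\bigcup_{j=n_0}^nZ_j\Big).
\]
The data $V_n(0)$ are bounded in every $C^k$, uniformly in $n$. By uniqueness, $V_n$ has period $2\pi\ell_n$ in $y_n$ and period $2\pi\ell_{n-1}$ in $y_{n+1}$. We set $I_n:=[t_{n-1},t_n]$ for $n\ge n_0$ and $I_{n_0-1}:=[0,t_{n_0-1}]$. For $j<n_0$ we agree that $V_j=\mathcal S$ and that $S_j$, $U_j$, $r_j$, $\phi_j$ vanish.

\begin{proposition}\label{P:glue}
For every $n\ge n_0$ the solution $V_n$ is global, $|V_n|\le1$, and
\begin{align}
\|r_n(t)\|_\infty&\le\ell_n^{-10}&&\forall t\le t_n,\label{ind r}\\
|N_n(x,t)|&\le\ell_n^2\exp\Big(-\frac t{50\ell_n^2}-\frac{D_n(z)}{50\ell_n}\Big)&&\forall t\ge0,\label{ind N}\\
\|M_n(t)-\mathcal S(t)\|_\infty&\le(1+t)^{-1/2}&&\forall t\ge0.\label{ind M}
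\end{align}
\end{proposition}

\begin{proof}
We argue by induction, noting that $N_{n_0-1}=0$ and $M_{n_0-1}=\mathcal S$. Assume the claim for all indices below $n$. We use Section~\ref{S:weights} with $\ell=\ell_n$, and abbreviate $r=r_n$.

\step{1}{The background flow}

After rescaling, \eqref{U eq} is the equation of Proposition~\ref{P:block} with
\[
\omega(z,t)=\ell_n\,(M_{n-1}\cdot e_n-S_n)(\ell_nz,\ell_n^2t).
\]
This drift is admissible. Indeed, $M_{n-1}-\mathcal S$ contributes at most $t^{-1/2}$ by \eqref{ind M}. By \eqref{S}, the $S_j$ with $j>n$ contribute at most $K_n^{-1+o(1)}$. The contribution of the $S_j$ with $j<n$ has time integral at most $K_{n-1}^{-1+o(1)}$, and it is $o(1)$ for $t\ge s_n/2$.

Hence $U_n=K_n\ell_n^{-1}h(y_n/\ell_n,z/\ell_n,t/\ell_n^2)$. By \eqref{h size} and \eqref{tail}, its Fourier coefficients in $y_n$ satisfy
\begin{equation}\label{U}
\sum_{1\le|k|\le q_n}|U_{n,k}(z,t)|\le n^C\frac{K_n}{\ell_n}\exp\Big(-\frac t{\ell_n^2}+\alpha^2t-\alpha\dist(z,Z_n)\Big)\qquad\forall\alpha\ge0 .
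\end{equation}
By \eqref{h grad}, there is an absolute constant $C_0$ such that
\begin{equation}\label{grad U}
\int_{I_n}\|\nabla U_n\|_\infty\,dt\le n^{C_0}K_n,\qquad\ell_{n-1}^2\int_{I_n}\|\nabla U_n\|_\infty^2\,dt\le\frac{K_n^{2+o(1)}}{K_{n-1}^2}\le K_n^{1/4}.
\end{equation}
The same bounds hold for the smaller indices.

Let $n_0-1\le j\le n$. We have $\overline V_n=V_{j-1}+\sum_{i=j}^nU_ie_{i+1}+\sum_{i=j}^{n-1}r_i$. On $I_j$, the terms $N_{j-1}$, $\sum_{i<j}S_ie_i$ and $\sum_{i\ge j}r_i$ are $O(\ell_j^{-10})$. The terms $\sum_{i>j}S_ie_i$ and $\sum_{i\ge j+2}U_ie_{i+1}$ are at most $K_j^{b^2-b-1+o(1)}\ell_j^{-1}$. All of these are much smaller than $t_j^{-1/2}=K_j^{-1/8}\ell_j^{-1}$. With \eqref{ind M} we obtain
\begin{equation}\label{background}
\big|\overline V_n-S_je_j-U_je_{j+1}-\mathbf 1_{\{j<n\}}U_{j+1}e_j\big|\le2(1+t)^{-1/2}\qquad\text{on }I_j .
\end{equation}

\step{2}{The error equation}

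By \eqref{U eq}, the error satisfies $r(0)=0$ and
\begin{equation}\label{r eq}
\partial_tr-\Delta r+\PP\dv\big(\overline V_n\otimes r+r\otimes\overline V_n+r\otimes r+F\big)=0,
\end{equation}
where $F:=U_n(N_{n-1}\otimes e_{n+1}+e_{n+1}\otimes N_{n-1})$.

Let $m:=\ell_n/\ell_{n-2}$. For $\beta\in\Z/m\Z$, let $w_\beta$ be the part of a function $w$ made of the modes $e^{iky_n/\ell_n}$ with $k\equiv\beta$. Let $|\beta|$ be the smallest such $|k|$. The map $w\mapsto w_\beta$ is an average of $m$ translations with unimodular coefficients. All the fields $V_j$, $U_j$, $r_j$ with $j<n$, and all functions of $z$, lie in the class $\beta=0$.

Define
\[
\lambda_j:=0\quad(j\le n-2),\qquad\lambda_{n-1}:=n^{C_0+53},\qquad\lambda_n:=K_n^{1/4},
\]
and, with an absolute constant $C_1$ to be fixed in Step 3,
\[
\rho(t):=\frac{C_1\lambda_{n-1}}{\ell_n}\int_{\min(t,t_{n-1})}^{t_{n-1}}\|U_{n-1}(s)\|_\infty\,ds .
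\]
The function $\rho$ is non-increasing and vanishes on $I_n$. By \eqref{U} we have $\rho\le n^C$. We use the time-dependent norms
\[
\tn w:=\sum_\beta e^{\rho|\beta|}\|w_\beta\|_\infty,\qquad[w]^2:=\sum_\beta e^{2\rho|\beta|}\|w_\beta\|_{z_0}^2 .
\]
Since $|\beta|$ is subadditive, $\tn{ww'}\le\tn w\,\tn{w'}$ and $[ww']\le\tn w\,[w']$.

Because $e^{\rho q_n}=K_n^{o(1)}$, we have $\tn{U_n}\le K_n^{1+o(1)}\ell_n^{-1}$. So \eqref{background} also holds in the norm $\tn\cdot$. Next, use \eqref{ind N} for $N_{n-1}$ and \eqref{U} with $\alpha=1/(50\ell_{n-1})$. By \eqref{sep} we have $D_{n-1}+\dist(\cdot,Z_n)\ge\frac12d_n+\frac12D_n$. Lemma~\ref{L:weights}(c) then yields
\begin{equation}\label{F}
\tn F\le1,\qquad[F]\le\ell_n^3\,e^{-\Lambda/100}e^{-\frac\mu2D_n(z_0)},\qquad\text{where }\ \Lambda:=\frac{d_n}{\ell_{n-1}}=\frac{K_{n-1}}{n^{52}}.
\end{equation}

\step{3}{An anisotropic energy}

Suppose that $\tn r\le\ell_n^{-10}$ on $[0,T]$ for some $T\le t_n$. Fix $j\le n$ and work on $I_j\cap[0,T]$. Abbreviate $U=U_j$, $e=e_{j+1}$ and $\partial=\partial_{j+1}$, so that $\partial U=0$. Let $r':=r-(r\cdot e)e$. Let $\Pi$ be the projection on the frequencies smaller than $1/(2\ell_{j-1})$ in the direction $e$. We consider
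\[
\mathcal Y_j:=[r]^2+\lambda_j^2\,[\Pi r']^2 .
\]
With $B:=\overline V_n-Ue+\frac12r$, equation \eqref{r eq} reads
\[
\partial_tr-\Delta r+U\partial r+(r'\cdot\nabla U)e+\nabla\pi=-\PP\dv(B\otimes r+r\otimes B+F).
\]
The fields $U\partial r$ and $(r'\cdot\nabla U)e$ have the same divergence, and their vertical components have zero horizontal average. The pressure therefore has two expressions,
\begin{equation}\label{pressure}
\nabla\pi=-2\QQ\big((r'\cdot\nabla U)e\big)=-2\QQ(U\partial r).
\end{equation}
Multiplication by $U$ commutes with $\Pi$. It preserves the classes $\beta$ when $j<n$, and $\rho=0$ when $j=n$.

We test the equation with $r+\lambda_j^2\Pi r'$ in the scalar product of $[\cdot]$. The term $U\partial r$ drops out, since the spatial weight depends only on $z$. By Lemma~\ref{L:weights}(b), the Laplacian and the right-hand side together contribute at most
\[
-\tfrac14[\nabla r]^2+C\mu^2\mathcal Y_j+C(1+\lambda_j^2)\big(\tn B^2[r]^2+[F]^2\big).
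\]
We test the two remaining terms against $r$ using the first formula in \eqref{pressure}. Since $[r']\le[\Pi r']+2\ell_{j-1}[\nabla r]$, they contribute at most
\[
C\|\nabla U\|_\infty[r'][r]\le\tfrac14[\nabla r]^2+C\Big(\frac{\|\nabla U\|_\infty}{1+\lambda_j}+\ell_{j-1}^2\|\nabla U\|_\infty^2\Big)\mathcal Y_j .
\]
Against $\lambda_j^2\Pi r'$ only the pressure survives, and we use the second formula in \eqref{pressure}. There are three cases.
\begin{itemize}
\item If $j\le n-2$, the contribution vanishes because $\lambda_j=0$.
\item If $j=n$, it vanishes because $\partial\Pi r=0$. Indeed $r$ has period $2\pi\ell_{n-1}$ in $y_{n+1}$.
\item If $j=n-1$, then $\|\partial\Pi r_\beta\|_{z_0}\le|\beta|\ell_n^{-1}\|r_\beta\|_{z_0}$, and the contribution is at most
\[
\frac{C\lambda_{n-1}\|U_{n-1}\|_\infty}{\ell_n}\sum_\beta|\beta|e^{2\rho|\beta|}\big(\|r_\beta\|_{z_0}^2+\lambda_{n-1}^2\|\Pi r'_\beta\|_{z_0}^2\big).
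\]
For $C_1$ large, it is absorbed by the term in which $\partial_t$ falls on $\rho$.
\end{itemize}
We have shown that $\frac d{dt}\mathcal Y_j\le C\mathcal G_j\mathcal Y_j+C(1+\lambda_j^2)[F]^2$, where
\[
\mathcal G_j:=\frac{\|\nabla U_j\|_\infty}{1+\lambda_j}+\ell_{j-1}^2\|\nabla U_j\|_\infty^2+(1+\lambda_j^2)\tn B^2+\ell_n^{-2}.
\]

\step{4}{Proof of \eqref{ind r}}

By \eqref{S} and \eqref{background}, the integral of $\tn B^2$ over $I_j\cap[0,T]$ is at most $K_n^{o(1)}$ if $j=n$. If $j<n$, it is at most
\[
K_j^{o(1)}+K_{j+1}^{2+o(1)}\ell_{j+1}^{-2}\,t_j\le K_j^{1/2+o(1)}.
\]
Together with \eqref{grad U}, this gives
\[
\sum_{j\le n}\int_{I_j\cap[0,T]}\mathcal G_j\,dt\le K_{n-2}^{1+o(1)}+\frac{K_{n-1}}{n^{53}}+K_{n-1}^{1/2+o(1)}+K_n^{3/4+o(1)}=o(\Lambda),
\]
where we used $1<b<\frac43$. Passing from $\mathcal Y_{j-1}$ to $\mathcal Y_j$ costs a factor $1+\lambda_j^2$, which differs from $1$ only twice. Gr\"onwall's lemma and \eqref{F} now give
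\begin{equation}\label{r small}
[r(t)]\le e^{-\Lambda/200}e^{-\frac\mu2D_n(z_0)}\qquad\forall t\le T,\ \forall z_0 .
\end{equation}
To return to the uniform norm, apply Duhamel's formula to \eqref{r eq} over a time step $\delta=\ell_n^{-24}$. The tensor under the divergence has $\tn\cdot$ norm at most $C$. Hence
\[
\tn{r(t)}\le\ell_n^C\sup_{z_0}\,[r(t-\delta)]+C\sqrt\delta\le\tfrac12\ell_n^{-10},
\]
where the first term is absent if $t\le\delta$. By continuity, $V_n$ exists on $[0,t_n]$ and both \eqref{ind r} and \eqref{r small} hold there. By \eqref{background} we also have $|V_n|\le1$ there.

\step{5}{Proof of \eqref{ind N} and \eqref{ind M}}

We have $N_n=N_{n-1}+U_ne_{n+1}+r-\langle r\rangle$. Estimate these terms by the inductive hypothesis, by \eqref{U} with $\alpha=\mu$, and by \eqref{r small}. Since $t_n/\ell_n^2=o(\Lambda)$, we find for $t\le t_n$ that
\begin{equation}\label{N weighted}
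\|N_n(t)\|_{z_0}\le\ell_n^3\exp\Big(-\frac t{4\ell_n^2}-\frac\mu2D_n(z_0)\Big)\qquad\forall z_0 .
\end{equation}

Suppose that \eqref{N weighted} and $|V_n|\le1$ hold on $[0,T]$ for some $T\ge t_n$. Then \eqref{ind N} holds on $[0,T]$, by Section~\ref{S:mild} and Lemma~\ref{L:weights}(d). The vertical component $V_n^z$ equals $N_{j-1}^z+\sum_{i=j}^nr_i^z$, so it is at most $3\ell_j^{-10}$ on $I_j$. After time $t_n$ it is bounded by \eqref{ind N}. Since $t_j\le\ell_j^3$, in all cases $|V_n^z|\le\ell_{n_0-1}^{-1}(1+t)^{-2}$. The horizontal components of the mean satisfy
\[
(\partial_t-\partial_z^2)(M_n-\mathcal S)=-\partial_z\langle V_n^zV_n\rangle
\]
with zero initial datum. Therefore
\[
\|M_n(t)-\mathcal S(t)\|_\infty\le\frac C{\ell_{n_0-1}}\int_0^t\frac{ds}{(t-s)^{1/2}(1+s)^2}\le(1+t)^{-1/2},
\]
which is \eqref{ind M}. With \eqref{S} and \eqref{ind N}, it follows that $|V_n|\le2t_n^{-1/2}$ on $[t_n,T]$.

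It remains to propagate \eqref{N weighted} beyond $t_n$. We have $|V_n\otimes V_n-M_n\otimes M_n|\le2\|V_n\|_\infty|N_n|$ and $\|N_n\|_{z_0}\le\ell_n\|\nabla N_n\|_{z_0}$. As long as $|V_n|\le4t_n^{-1/2}=o(\ell_n^{-1})$, testing \eqref{NS} with $N_n$ and using Lemma~\ref{L:weights}(b) gives
\[
\frac12\frac d{dt}\|N_n\|_{z_0}^2\le-\frac1{4\ell_n^2}\|N_n\|_{z_0}^2 .
\]
So \eqref{N weighted} persists, and the previous paragraph improves the bound on $|V_n|$ to $2t_n^{-1/2}$. By continuity, all the estimates hold for all times.
\end{proof}

\section{Unmixing the scalar}\label{S:unmix}

By \eqref{ind r} and \eqref{U}, the sequence $V_n$ converges uniformly on $\R^3\times[0,T]$ for every $T$. Its limit $v$ is a smooth global mild solution of \eqref{NS}, with datum
\begin{equation}\label{datum}
v(\cdot,0)=\sum_{n\ge n_0}\big(S_n(\cdot,0)\,e_n+U_n(\cdot,0)\,e_{n+1}\big).
\end{equation}
The $n$-th term is bounded by $\ell_n^{\,b-2+o(1)}$, so $|v(\cdot,0)|\le\eps$ for $n_0$ large. Passing to the limit in \eqref{background}, we get
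\begin{equation}\label{v}
v=S_ne_n+U_ne_{n+1}+W,\qquad|W|\le|U_{n+1}|+2(1+t)^{-1/2}\qquad\text{on }I_n .
\end{equation}
By \eqref{b} we have $\ell_n^{\,b-2+o(1)}\le(1+t_n)^{-\gamma}$. Hence $|v(\cdot,t)|\le3(1+t)^{-\gamma}$ for all $t\ge0$.

Define the wave vectors
\[
\xi_n:=\sum_{j\ge n}\frac{e_j}{\ell_j},\qquad\text{so that }\ 0<|\xi_n|\le\frac2{\ell_n}.
\]

\begin{proposition}\label{P:unmix}
Let $\Theta$ solve \eqref{AD} with drift $v$ and datum $e^{i\xi_{n_0}\cdot x}$. Then
\[
\delta_n:=\big\|\Theta(\cdot,t_n)-e^{i\xi_{n+1}\cdot x}\big\|_B\le C\sqrt{\frac{1+\kappa}{n_0}}\qquad\forall n\ge n_0-1 .
\]
\end{proposition}

\begin{proof}
On $I_n$ we apply Lemma~\ref{L:phase} with
\[
\Phi:=\psi+\xi_{n+1}\cdot x,\qquad\psi:=\phi_n\Big(\frac{y_n}{\ell_n},\frac z{\ell_n},\frac t{\ell_n^2}\Big).
\]
Since $\psi$ does not depend on $y_{n+1}$, \eqref{v} gives
\[
\partial_t\Phi+v\cdot\nabla\Phi=\underbrace{\partial_t\psi+S_n\partial_n\psi+\frac{U_n}{\ell_{n+1}}}_{I}+\underbrace{W\cdot\nabla\psi}_{II}+\underbrace{(S_ne_n+W)\cdot\xi_{n+1}+U_n\,e_{n+1}\cdot\xi_{n+2}}_{III}.
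\]
We bound the integral over $I_n$ of the modulus of each term, uniformly in $x$.

For $I$ the bound is $C/q_n$, by \eqref{h phase}.

For $II$, note that $t\le\ell_n^2/A_n$ on the support of $\psi$. There $|U_{n+1}|\le e^{-d_{n+1}/\ell_n}$, by \eqref{sep} and \eqref{U} with $\alpha=1/\ell_n$. By \eqref{phi}, the bound is
\[
\frac{Cq_n}{\ell_n}\Big(\ell_n^2\,e^{-d_{n+1}/\ell_n}+\ell_nA_n^{-1/2}\Big)\le\frac C{q_n}.
\]

For $III$ we use \eqref{S}, \eqref{U} and $e_{n+1}\cdot\xi_{n+2}\le2/\ell_{n+3}$. The bound is
\[
\frac C{\ell_{n+1}}\Big(K_n^{o(1)}\ell_n+\frac{K_{n+1}^{1+o(1)}}{\ell_{n+1}}\,t_n+\sqrt{t_n}\Big)+n^C\frac{\ell_{n+1}}{\ell_{n+3}}\le K_n^{-1/2}.
\]

In addition,
\[
\int_{I_n}\|\nabla\Phi\|_\infty^2\,dt\le C\Big(\frac{q_n^2}{A_n}+\frac{t_n}{\ell_{n+1}^2}\Big)\le\frac C{q_n}.
\]
At time $t_n$ we have $\Phi=\xi_{n+1}\cdot x$. At time $t_{n-1}$, for $n\ge n_0$, the estimates \eqref{density}, \eqref{saw} and \eqref{phi} give $\|e^{i\Phi}-e^{i\xi_n\cdot x}\|_B\le Cn^{-3/2}$. Lemma~\ref{L:phase} therefore yields
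\[
\delta_{n_0-1}\le C\sqrt{1+\kappa}\;n_0^{-2},\qquad\delta_n\le\delta_{n-1}+C\sqrt{1+\kappa}\;n^{-3/2}.
\]
Summing over $n$ concludes the proof.
\end{proof}

\section{Homogeneous solutions}\label{S:hom}

For every homogeneous solution $(v,\theta)$, taking expectations in the equations shows that $\E v$ and $\E\theta$ are constant and that
\begin{equation}\label{variance}
\frac d{dt}\E\theta^2=-2\kappa\,\E|\nabla\theta|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:scalar}]
Let $v$ and $\Theta$ be as in Section~\ref{S:unmix}, and put $\theta:=\operatorname{Re}\Theta$ and $\xi:=\xi_{n_0}$. For $n_0$ large, Proposition~\ref{P:unmix} gives
\begin{equation}\label{lower}
\liminf_{R\to\infty}\fint_{Q_R}\theta(x,t_n)^2\,dx\ge\frac{1-\eps}2\qquad\forall n\ge n_0 .
\end{equation}
Let $\mathcal H$ be the closure of the set of space translates of $(v,\theta)$ under locally uniform convergence. By the uniform bounds on the derivatives, $\mathcal H$ is compact and consists of smooth functions. By dominated convergence in the Duhamel formulas, its elements are mild solutions. They all satisfy (i) and (ii).

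Each of the fields $S_n(\cdot,0)$ and $U_n(\cdot,0)$ in the uniformly convergent series \eqref{datum} is periodic with zero average in one variable. So the averages of $v(\cdot,0)$ over large cubes tend to zero, uniformly in the center. Consequently every translation invariant probability measure on $\mathcal H$ has $\E v=0$. By (ii) it also has $\E\theta=0$ and $\E\,\theta(x,0)^2=\frac12$.

Average the Dirac masses at the translates of $(v,\theta)$ over $Q_R$, and take a weak limit along a sequence $R\to\infty$. The limit is translation invariant. By \eqref{lower} and \eqref{variance} it satisfies
\[
\lim_{t\to\infty}\E\theta^2\ge\frac{1-\eps}2 .
\]
By \eqref{variance} this limit also exists for each ergodic component. By dominated convergence, at least one component satisfies the same inequality. That component satisfies (iii), again by \eqref{variance}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:energy}]
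Apply Theorem~\ref{T:scalar} with $\kappa=1$ and with $\eps^2/4$ in place of $\eps$. Set
\[
u:=\Big(v,\frac\eps2\,\theta,0,\dots,0\Big),
\]
regarded as a field on $\R^d$ that depends only on the first three variables. The fourth component of \eqref{NS} is then \eqref{AD}, so $u$ is a mild solution. Its law is homogeneous and ergodic with zero mean, and $|u(\cdot,0)|\le\eps$. Finally,
\[
2E(0)\le\frac{\eps^2}8\Big(1+\frac{\eps^2}2\Big),\qquad2E(t)\ge\frac{\eps^2}8\Big(1-\frac{\eps^2}4\Big),
\]
which gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:sharp}]
Write $\|w\|^2:=\E|w|^2$ for a stationary field $w$. The heat semigroup is a contraction for this norm. By ergodicity and the spectral theorem, it tends strongly to zero on fields with zero mean. For $0<s<t$, Duhamel's formula and the Cauchy--Schwarz inequality give
\[
\|\theta(t)\|\le\|e^{\kappa(t-s)\Delta}\theta(s)\|+C\Big(\int_s^\infty(1+t')^{-2\gamma}\,dt'\Big)^{1/2}\Big(\int_0^\infty\|\nabla\theta(t')\|^2\,dt'\Big)^{1/2}.
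\]
The last factor is finite by \eqref{variance}. Let first $t\to\infty$ and then $s\to\infty$.
\end{proof}

\end{document}
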